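\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[Theorem]{Definition}
\newtheorem{example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fqb}{\overline{\mathbb{F}}_q}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\Ci}{\mathbb{C}_\infty}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Zp}{\mathbb{Z}[1/p]}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\tpi}{\tilde{\pi}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
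\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\dv}{div}

\title[Unique factorization of periods]{Units and unique factorization in the ring of periods of $t$-motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is conjectured that $1/\pi$ is not a period in the sense of Kontsevich and Zagier, and the units of the ring of periods are unknown. We solve the corresponding problem for Anderson's $t$-motives by determining all divisibilities among their periods. Every nonzero period is, in exactly one way, the product of an algebraic number, a period of CM type, and powers of irreducible periods with exponents in $\mathbb{Z}[1/p]$. In particular, the reciprocal of a transcendental period is never a period. We also show that the odd Carlitz zeta values are irreducible.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

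Let $q$ be a power of a prime number $p$. Function field arithmetic is guided by a dictionary in which $A:=\Fq[\theta]$, $K:=\Fq(\theta)$ and $K_\infty:=\Fq((1/\theta))$ replace $\mathbb{Z}$, $\mathbb{Q}$ and $\mathbb{R}$. The completed algebraic closure $\Ci$ of $K_\infty$ replaces $\mathbb{C}$, and the algebraic closure $\Kb\subset\Ci$ of $K$ replaces $\overline{\mathbb{Q}}$. This paper is about the counterpart of the periods of Kontsevich and Zagier \cite{KZ}. These are the complex numbers whose real and imaginary parts are absolutely convergent integrals
\[
 \int_\Delta f(x_1,\dots,x_n)\,dx_1\cdots dx_n ,
\]
where the rational function $f$ and the semialgebraic set $\Delta$ are defined over $\mathbb{Q}$. They form a ring $\PP_{\mathrm{KZ}}$, and very little is known about divisibility in it. A well-known conjecture says that $1/\pi\notin\PP_{\mathrm{KZ}}$ (see \cite{KZ}, \cite{Wal}). Fischler and Rivoal \cite{FR14} raised the problem of finding the units of the ring of values of $G$-functions, which is expected to equal $\PP_{\mathrm{KZ}}[1/\pi]$. They recently proved that the related ring of values of $E$-functions is not a field \cite{FR26}.

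In positive characteristic, periods come from the $t$-motives of Anderson \cite{And}. Let $\TT\subset\Ci[[t]]$ be the ring of series converging on the closed unit disc, and put $(\sum a_it^i)^{(n)}:=\sum a_i^{q^n}t^i$. We consider all pairs $\Phi\in\Mat_r(\Kb[t])$, $\Psi\in\GL_r(\TT)$ such that
\begin{equation}\label{EqPair}
 \Psi^{(-1)}=\Phi\Psi,\qquad \det\Phi=c\,(t-\theta)^s\quad(c\in\Kb^\times,\ s\geq0).
\end{equation}
The matrix $\Psi$ is then entire and $\Psi(\theta)$ is invertible. Following \cite[\S1.1]{Pap}, we call the elements of
\[
 \PP:=\operatorname{Span}_{\Kb}\{\text{entries of }\Psi(\theta)^{-1}\mid(\Phi,\Psi)\text{ satisfies }\eqref{EqPair}\}
\]
\textit{periods}. Taking Kronecker products shows that $\PP$ is a ring. It contains the Carlitz period $\tpi$, the periods and quasi-periods of Drinfeld modules over $\Kb$ \cite{CP}, the Carlitz logarithms of algebraic points \cite{Pap}, the Carlitz zeta values $\zeta(n)=\sum_{a\text{ monic}}a^{-n}$, and Thakur's multiple zeta values \cite{AT90}, \cite{AT09}.

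The algebraic relations within many particular families of periods are known. Building on the criterion of Anderson, Brownawell and Papanikolas \cite{ABP}, Papanikolas \cite{Pap} proved the analogue of Grothendieck's period conjecture and applied it to Carlitz logarithms. Chang and Yu \cite{CY} treated zeta values, and Chang and Papanikolas \cite{CP} treated Drinfeld modules.

Two works are closer to our subject. Brownawell, Chang, Papanikolas and Wei \cite{BCPW} found all relations among the period symbols of a CM field, and Lai \cite{Lai} showed that multiple zeta values generate a polynomial algebra. Such results describe a given subring of $\PP$. They do not tell us how its elements factor in $\PP$, since the factors may be periods of any $t$-motive.

In this paper we determine the multiplicative structure of the whole ring $\PP$. Let $\mathcal{G}$ be the absolute Galois group of $\Fq(t)$, and let $\mathcal{C}$ be the additive group of locally constant functions $\mathcal{G}\to\Zp$. Our main result is as follows.

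\begin{Theorem}\label{main}
There exist a homomorphism $\mathbf{p}:\mathcal{C}\to\Ci^\times$ with $\mathbf{p}(1)\in\Kb^\times\tpi$ and a set $\mathcal{Q}$ of nonzero periods such that every nonzero element $x$ of the fraction field of $\PP$ has a unique expression
\[
 x=c\cdot\mathbf{p}(\Xi)\cdot\prod_{y\in\mathcal{Q}}y^{e_y}
 \qquad(c\in\Kb^\times,\ \Xi\in\mathcal{C},\ e_y\in\Zp)
\]
with almost all $e_y$ equal to $0$. We have $x\in\PP[1/\tpi]$ if and only if all $e_y\geq0$. We have $x\in\PP$ if and only if all $e_y\geq0$ and $\Xi\geq0$.
\end{Theorem}

The numbers $\mathbf{p}(\Xi)$ are of CM type in the following sense. Over $\Zp$, the group $\mathcal{C}$ is generated by the indicator functions of cosets of open normal subgroups. For such a function $\Xi$, the number $\mathbf{p}(\Xi)$ is a period of a $t$-motive which has rank one over a finite extension of $\Fq(t)$. The theorem answers the function field versions of the questions above.

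\begin{Corollary}\label{CorUnits}
The following hold.
\begin{enumerate}
\item $\PP^\times=\Kb^\times$. Thus the reciprocal of a transcendental period is not a period.
\item $\PP[1/\tpi]^\times=\Kb^\times\cdot\mathbf{p}(\mathcal{C})$.
\item The ring $\PP$ is perfect and integrally closed, and any two periods have a greatest common divisor. An $m$-th root of $\tpi$ is a period if and only if $m$ is a power of $p$.
\end{enumerate}
\end{Corollary}

Since $\PP$ is perfect, the usual notion of an irreducible element has to be adjusted. We call a transcendental period $x$ \textit{irreducible} if all of its divisors in $\PP$ have the form $cx^e$ with $c\in\Kb^\times$ and $e\in\Zp$. We will see that the irreducible periods are the numbers $cy^{p^k}$ with $c\in\Kb^\times$, $y\in\mathcal{Q}$ and $k\in\mathbb{Z}$. The Carlitz period is not among them, but many familiar numbers are.

\begin{Theorem}\label{ThmIrr}
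The following periods are irreducible:
\begin{enumerate}
\item $\zeta(n)$, for $n\geq1$ not divisible by $q-1$;
\item every $\lambda\notin K\tpi$ whose Carlitz exponential lies in $\Kb$;
\item every nonzero $\Kb$-linear combination of the periods and quasi-periods of a Drinfeld module over $\Kb$ of rank at least $2$ with endomorphism ring $A$.
\end{enumerate}
Consequently, if $x$ and $x'$ are two of these numbers and $\tpi^mx'/x$ is a period for some $m$, then $x'\in\Kb^\times x^{p^k}$ for some $k\geq0$.
\end{Theorem}

The single statement $1/\tpi\notin\PP$ is a short consequence of Papanikolas' theorem (Example \ref{ExPi}). The results above require, in addition, information on the Galois group of the category of all $t$-motives. Our arguments do not apply to $\PP_{\mathrm{KZ}}$.

The plan of the paper is as follows. In Section \ref{SPrelim} we recall $t$-motives (\S\ref{SSmotives}), identify $\PP[1/\tpi]$ with the coordinate ring of their Galois group (\S\ref{SSPap}), and collect facts on algebraic groups (\S\ref{SSgroups}). Section \ref{SFact} begins with examples. In \S\ref{SSval} we construct a valuation which cuts out $\PP$ inside $\PP[1/\tpi]$. In \S\ref{SScoeff} and \S\ref{SSunits} we compute the characters of the Galois group and show that every divisor on one of its algebraic quotients becomes principal on the whole group. In \S\ref{SSetale} we show that such a divisor breaks into only finitely many pieces. These results are combined in \S\ref{SSproof}.

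\section{Preliminaries}\label{SPrelim}

This section gathers the material on $t$-motives and algebraic groups which the proof uses. Our main references are \cite{ABP}, \cite{DM} and \cite{Pap}.

We write $\LL$ for the fraction field of $\TT$ and put $F:=\Fq(t)$. This is the subfield of $\LL$ fixed by twisting. We fix an algebraic closure $\Fb$ of $F$, so that $\mathcal{G}=\operatorname{Aut}(\Fb/F)$, and an isomorphism of $\Fq$-algebras $\iota:\Kb\to\Fb$ with $\iota(\theta)=t$. For $x\in\Kb$ we put $x^{(i)}:=x^{q^i}$, and we let $\mathcal{O}_x$ be the localization of $\Kb[t]$ at $t-x$. The \textit{orbit} of $x$ is $\{x^{(i)}\mid i\in\mathbb{Z}\}$.

The entire function
\[
 \Omega:=(-\theta)^{-q/(q-1)}\prod_{i\geq1}\bigl(1-t/\theta^{q^i}\bigr)\in\TT^\times
\]
satisfies $\Omega^{(-1)}=(t-\theta)\Omega$, and $\tpi=-1/\Omega(\theta)$. For a pair as in \eqref{EqPair}, the matrix $\Psi$ is entire by \cite[Proposition 3.1.3]{ABP}, and comparing functional equations gives $\det\Psi\in\Kb^\times\Omega^s$. The Taylor coefficients of $\Psi$ lie in $\Kb$, because $\Psi=\Phi^{(1)}\Psi^{(1)}$ exhibits them successively as solutions of \'etale systems of equations.

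\subsection{$t$-motives and their lattices}\label{SSmotives}
A \textit{pre-$t$-motive} is a finite dimensional $\Kb(t)$-vector space $M$ with an additive bijection $\sigma$ such that $\sigma(fm)=f^{(-1)}\sigma(m)$. If $\sigma\mathbf{m}=\Phi\mathbf{m}$ for a basis $\mathbf{m}$, written as a column, we say that $\Phi$ \textit{defines} $M$. The \textit{Betti realization} $M^B$ is the $F$-vector space of $\sigma$-invariants of $\LL\otimes_{\Kb(t)}M$.

We call $M$ \textit{rigid analytically trivial} if $\LL\otimes_FM^B=\LL\otimes_{\Kb(t)}M$. This means that $\Psi^{(-1)}=\Phi\Psi$ for some $\Psi\in\GL_r(\LL)$, and then $\Psi^{-1}\mathbf{m}$ is a basis of $M^B$. If $\Phi$ is as in \eqref{EqPair}, one can take $\Psi\in\GL_r(\TT)$ \cite[Proposition 3.3.9]{Pap}. With the fiber functor $M\mapsto M^B$, these objects form a neutral Tannakian category over $F$ \cite[Theorem 3.3.15]{Pap}. The \textit{Carlitz motive} $C$ is defined by $\Phi=(t-\theta)$.

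We need to express the condition on $\Phi$ in \eqref{EqPair} without reference to a basis. Let $\Lambda$ be a $\Kb[t]$-lattice in a pre-$t$-motive $M$, and write $\Lambda_x:=\mathcal{O}_x\Lambda$. Let $S$ be the finite set of $x\in\Kb$ with $\Lambda_x\neq(\sigma\Lambda)_x$. The lattices $\sigma^k\Lambda$ and $\sigma^{k+1}\Lambda$ differ at $x$ exactly when $x^{(k)}\in S$. If $|x|>1$, the points $x^{(k)}$ are distinct, so we may define
\[
 M_x^+:=(\sigma^k\Lambda)_x\quad(k\gg0),\qquad M_x^-:=(\sigma^k\Lambda)_x\quad(k\ll0).
\]
These $\mathcal{O}_x$-lattices do not depend on $\Lambda$, since two lattices differ at only finitely many points. It follows that $M\mapsto M_x^\pm$ are exact functors which commute with tensor products and duals. We also have $\sigma(M_x^\pm)=M^\pm_{x^{(-1)}}$. The pair $M_\theta^\pm$ is an algebraic version of the pair of lattices used in Pink's Hodge theory (see \cite{HJ}).

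\begin{definition}
A \textit{$t$-motive} is a rigid analytically trivial pre-$t$-motive $M$ such that $M_x^+=M_x^-$ for all $x$ with $|x|>1$ outside the orbit of $\theta$. It is \textit{effective} if moreover $M_\theta^+\subset M_\theta^-$.
\end{definition}

The $t$-motives form a Tannakian subcategory $\mathcal{T}$. Direct sums, tensor products and subquotients of effective objects are effective. For any $M\in\mathcal{T}$, the object $M\otimes C^{\otimes n}$ is effective for large $n$.

\begin{Lemma}\label{LemModel}
A rigid analytically trivial pre-$t$-motive $M$ is an effective $t$-motive if and only if it has a basis $\mathbf{m}$ with $\sigma\mathbf{m}=\Phi\mathbf{m}$ and $\Phi$ as in \eqref{EqPair}. In that case $\mathbf{m}$ is a basis of $M_\theta^-$ and $\sigma\mathbf{m}$ is a basis of $M_\theta^+$.
\end{Lemma}

\begin{proof}
For the lattice spanned by such a basis we have $S\subset\{\theta\}$. This gives the ``if'' part and the last assertion.

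Conversely, let $M$ be effective. Choose any lattice $\Lambda\subset M$ and an $\Fq[t]$-lattice $L\subset M^B$. For $|x|\leq1$, let $\TT_x$ be the localization of $\TT$ at $t-x$, and put $\Lambda'_x:=M\cap\TT_xL$. The $\TT_x$-lattices $\TT_xL$ and $\TT_x\Lambda$ are commensurable. They are equal for almost all $x$, because a nonzero element of $\TT$ has finitely many zeros. Hence $\Lambda'_x$ is an $\mathcal{O}_x$-lattice, and it equals $\Lambda_x$ for almost all such $x$.

For $|x|>1$, put $\Lambda'_x:=M_x^+$ if $x=\theta^{(i)}$ with $i\geq1$, and $\Lambda'_x:=M_x^-$ otherwise. We have $\Lambda_x=M_x^+$ if $x^{(k)}\notin S$ for all $k\geq0$, and $\Lambda_x=M_x^-$ if $x^{(k)}\notin S$ for all $k<0$. So again $\Lambda'_x=\Lambda_x$ for almost all $x$.

The $\Lambda'_x$ are therefore the localizations of a lattice $\Lambda'$. By construction, $\sigma\Lambda'$ and $\Lambda'$ agree away from $\theta$, and $(\sigma\Lambda')_\theta=M_\theta^+\subset M_\theta^-=\Lambda'_\theta$. Any basis of $\Lambda'$ has the required property.
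\end{proof}

If $\Phi$ is replaced by $(t-\theta)^n\Phi$ with $n$ large, the relation $c(t-\theta)^{n+s}\mathbf{m}=\operatorname{adj}(\Phi)\,\sigma\mathbf{m}$ shows that the lattice spanned by $\mathbf{m}$ is finitely generated over $\Kb[\sigma]$. Thus $\mathcal{T}$ is the category of $t$-motives of \cite{Pap}.

\subsection{Papanikolas' theorem and the ring of periods}\label{SSPap}
Let $\Gamma$ be the Tannakian group of $\mathcal{T}$, and let $\Gamma_M$ be that of the Tannakian subcategory $\langle M\rangle$ generated by $M$. All the transcendence theory we need is contained in the following result.

\begin{Theorem}[{\cite[\S4.3, Theorems 4.5.10 and 5.2.2]{Pap}}]\label{ThmPap}
Let $(\Phi,\Psi)$ satisfy \eqref{EqPair} and let $M$ be defined by $\Phi$. Then $\Gamma_M$ is smooth and geometrically connected over $F$, and $\dim\Gamma_M$ is the transcendence degree of $\Kb(\Psi(\theta))$ over $\Kb$.
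\end{Theorem}

The coordinate ring $F[\Gamma]$ is the union of the rings $F[\Gamma_M]$ with $M$ effective. Let $F[\Gamma]^+$ be the span of the matrix coefficients of the representations $M^B$ with $M$ effective, and put
\[
 R:=\Fb\otimes_FF[\Gamma],\qquad R^+:=\Fb\otimes_FF[\Gamma]^+ .
\]
The ring $R$ is a domain by Theorem \ref{ThmPap}. The group $\mathcal{G}$ acts on it through the first factor and preserves the subring $R^+$.

\begin{Proposition}\label{PropPer}
There is a ring isomorphism $\per:R\to\PP[1/\tpi]$ extending $\iota^{-1}$ with the following property. For $\Phi$, $\Psi$ and $M$ as in Theorem \ref{ThmPap}, it maps the $\Fb$-span of the matrix coefficients of $M^B$ onto the $\Kb$-span of the entries of $\Psi(\theta)^{-1}$. In particular, $\per(R^+)=\PP$.
\end{Proposition}

\begin{proof}
In this proof we identify $\Fb$ with $\Kb$ by $\iota$. The functor $H(M):=M_\theta^-/(t-\theta)M_\theta^-$ is a fiber functor on $\mathcal{T}$ with values in $\Kb$-vector spaces. By Lemma \ref{LemModel}, applied to $M\otimes C^{\otimes n}$, the coordinates of an element of $M^B$ in a basis of $M_\theta^-$ are meromorphic on $\Ci$ and regular at $\theta$. Evaluating them at $\theta$ gives an isomorphism of tensor functors
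\[
 \Ci\otimes_FM^B\longrightarrow\Ci\otimes_{\Kb}H(M).
\]
For effective $M$, its matrix is $\Psi(\theta)^{-1}$.

On $\langle M\rangle$, the tensor isomorphisms from $H$ to $\Kb\otimes_F(-)^B$ form a torsor under $\Gamma_{M,\Kb}$ \cite[Theorem 3.2]{DM}. The transition maps between these torsors are surjective on $\Kb$-points. Since $\Kb$ is countable, $\mathcal{T}$ is an increasing union of a sequence of categories $\langle M\rangle$. So there is such a tensor isomorphism on all of $\mathcal{T}$. Composing the two isomorphisms, we obtain a point $\varpi\in\Gamma(\Ci)$, and we put $\per(f):=f(\varpi)$.

The assertion on matrix coefficients holds by construction. The image of $\Fb[\Gamma_M]$ is generated by the entries of $\Psi(\theta)^{-1}$ and by $\det\Psi(\theta)\in\Kb^\times\tpi^{-s}$. Its transcendence degree is $\dim\Gamma_M$ by Theorem \ref{ThmPap}. As $\Fb[\Gamma_M]$ is a domain of that dimension, $\per$ is injective on it. Taking the union over $M$ completes the proof.
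\end{proof}

\subsection{Facts on algebraic groups}\label{SSgroups}
By a \textit{level} we mean a quotient $G$ of $\Gamma_{\Fb}$ of finite type, or equivalently a finitely generated Hopf subalgebra $\Fb[G]\subset R$. Every level is smooth and connected, since $R$ is a domain. A \textit{map of levels} $G'\to G$ is the homomorphism given by an inclusion $\Fb[G]\subset\Fb[G']$. Both $\Fb[G']$ and $R$ are faithfully flat over $\Fb[G]$.

We use the following facts on a smooth connected affine group $G$ over $\Fb$.
\begin{enumerate}
\item[(G1)] Every unit of $\Fb[G]$ is a constant multiple of a character \cite{Ros}.
\item[(G2)] Every $\mathbb{G}_m$-torsor over $G$ underlies a central extension of $G$ by $\mathbb{G}_m$. See \cite[Th\'eor\`eme 5.6]{CT}. The general case reduces to the reductive one, because $G$ and its reductive quotient have the same Picard group.
\item[(G3)] Let $W\ni1$ be the image of an irreducible variety under a morphism to $G$. Then the subgroup generated by $W$ is closed and connected, and it equals $(WW^{-1})^{2\dim G}$. See \cite[Proposition 2.2]{Bor} and its proof.
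\item[(G4)] A finite \'etale normal subgroup of $G$ is central. If $G$ is commutative and killed by $p$, then it is a vector group, that is, a power of $\mathbb{G}_a$.
\end{enumerate}

\section{Factorization of periods}\label{SFact}

In this section we prove the results of the introduction. By Proposition \ref{PropPer}, a nonzero period is a function on some level, and we would like to factor it according to the components of its divisor. There are three obstacles. The factors must lie in $R^+$, the components need not be principal, and they may break up further at higher levels. These are dealt with in Proposition \ref{PropEff}, Corollary \ref{CorPic} and Corollary \ref{CorSat}, respectively.

\subsection{Two simple examples}
We first look at the periods of $t$-motives of rank one and two, where the relevant phenomena can be seen directly.

\begin{example}\label{ExPi}
Let $\chi_C\in F[\Gamma]$ be the character by which $\Gamma$ acts on $C^B$, so that $\per(\chi_C)\in\Kb^\times\tpi$. Suppose that $1/\tpi\in\PP$. Then $\chi_C^{-1}$ lies in the $F$-span of the matrix coefficients of an effective $M$. As a representation of $\Gamma$, this span is a quotient of a sum of copies of $M^B$. Its subrepresentation $F\chi_C^{-1}$ would then correspond to an effective $t$-motive, but the dual of $C$ is not effective. Hence $1/\tpi\notin\PP$.

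On the other hand, $\tpi$ factors. Let $\Omega_{\mathrm{e}}$ and $\Omega_{\mathrm{o}}$ be the products of the terms $1-t/\theta^{q^i}$ over even and odd $i\geq1$, respectively. For $\alpha\in\mathbb{F}_{q^2}\setminus\Fq$, the pair
\[
 \Phi=\begin{pmatrix}0&1\\1-t/\theta&0\end{pmatrix},\qquad
 \Psi=\begin{pmatrix}\Omega_{\mathrm{e}}&0\\0&\Omega_{\mathrm{o}}\end{pmatrix}
 \begin{pmatrix}1&\alpha\\1&\alpha^q\end{pmatrix}
\]
satisfies \eqref{EqPair}. So $1/\Omega_{\mathrm{e}}(\theta)$ and $1/\Omega_{\mathrm{o}}(\theta)$ are periods, and their product lies in $\Kb^\times\tpi$.
\end{example}

\begin{example}\label{ExLog}
Let $n\geq1$, and let $u\in\Kb[t]$ have coefficients of absolute value less than $|\theta|^{nq/(q-1)}$. We put
\[
 \mathcal{L}:=\sum_{i\geq0}\frac{u^{(i)}}{(t-\theta^q)^n\cdots(t-\theta^{q^i})^n}.
\]
Then \eqref{EqPair} holds for
\[
 \Phi=\begin{pmatrix}(t-\theta)^n&0\\u^{(-1)}(t-\theta)^n&1\end{pmatrix},\qquad
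 \Psi=\begin{pmatrix}\Omega^n&0\\\Omega^n\mathcal{L}&1\end{pmatrix},
\]
and $\Phi$ defines an extension $M$ of the trivial $t$-motive by $C^{\otimes n}$. Assume that $\mathcal{L}(\theta)$ and $\tpi$ are algebraically independent. By Theorem \ref{ThmPap}, the level $G=\Gamma_{M,\Fb}$ has dimension $2$. It is therefore the group of pairs $(a,b)$ with $a\neq0$ and product $(a,b)(a',b')=(aa',b+ab')$. Here $1$, $a=\chi_C^n$ and $b\in F[\Gamma]$ span the matrix coefficients of $M^B$. By Proposition \ref{PropPer}, we have $\mathcal{L}(\theta)=\per(f)$ with
\begin{equation}\label{Eqf}
 f=c_0+c_1a+c_2b\qquad(c_i\in\Fb,\ c_2\neq0).
\end{equation}

We claim that $f$ has a prime divisor as its divisor on every level $G'$ for which $G'\to G$ is an \'etale isogeny. Write $G'=U'\rtimes T'$, where $U'\simeq\mathbb{G}_a$ and $T'\simeq\mathbb{G}_m$ lies over the torus $b=0$. As $G$ is not commutative, $T'$ acts on $U'$ with a nonzero weight. So the kernel of the isogeny, being central, lies in $T'$, and $U'$ maps isomorphically onto the subgroup $a=1$. Hence $\Fb[G']=\Fb[a_1^{\pm1},b]$, where $a$ is a power of $a_1$. Since $f$ has degree one in $b$ with constant leading coefficient, the claim follows.
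\end{example}

\subsection{Construction of a valuation}\label{SSval}
The goal of this subsection is a numerical criterion for membership in $R^+$. We begin by extracting $p$-th roots.

\begin{Lemma}\label{LemPerfect}
The $p$-th root of a period is a period. Hence $R^+$ and $R$ are perfect rings.
\end{Lemma}

\begin{proof}
Let $(\Phi,\Psi)$ satisfy \eqref{EqPair}. Take the $p$-th roots of all coefficients and rename the variable $w$. This gives matrices $\Phi_1(w)$ and $\Psi_1(w)$ with
\[
 \Psi_1^{(-1)}=\Phi_1\Psi_1,\qquad\det\Phi_1=c^{1/p}(w-\theta^{1/p})^s .
\]
Put $t=w^p$. The Tate algebra in $w$ is free over $\TT$ with basis $1,w,\dots,w^{p-1}$, and its regular representation commutes with twisting. Applying this representation to each entry, we get matrices $\Phi_2$ and $\Psi_2$ of size $rp$. They satisfy \eqref{EqPair}, because $\det\Phi_2=(\det\Phi_1)^p=c(t-\theta)^s$.

Write $\Psi_1^{-1}=\sum_{i<p}w^i\Theta_i(t)$. The entries of the $\Theta_i$ occur among those of $\Psi_2^{-1}$, so their values at $\theta$ are periods. The entries of $\Psi_1(\theta^{1/p})^{-1}=\sum_i\theta^{i/p}\Theta_i(\theta)$ are thus periods. They are the $p$-th roots of the entries of $\Psi(\theta)^{-1}$. Since taking $p$-th roots is additive, the lemma follows.
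\end{proof}

Let $z$ be a new variable and put $\DD:=\bigcup_k\Fb[[z^{1/p^k}]]$. This is a henselian valuation ring with residue field $\Fb$. Its valuation $\ord$, normalized by $\ord z=1$, takes values in $\Zp$. By Hensel's lemma and perfectness, there is a unique $\Fq$-algebra homomorphism $j:\Kb\to\DD$ which lifts $\iota$ and sends $\theta$ to $t-z$. We extend it by $j(t):=t$. Then $j(t-\theta)=z$, and $j(t-x)$ is a unit for $x\neq\theta$. So we obtain an $F$-algebra homomorphism
\[
 j:\Kb(t)\longrightarrow\DD[1/z],\qquad\ord\circ j=\ord_{t=\theta}.
\]

Let $M$ be effective and put $G:=\Gamma_{M,\Fb}$. The functors $N\mapsto\DD\otimes_jN_\theta^\pm$ are fiber functors on $\langle M\rangle$ with values in $\DD$-modules. The associated $G$-torsors over $\DD$ are smooth, so they have sections. We choose tensor isomorphisms $\alpha^\pm:\DD\otimes_FN^B\to\DD\otimes_jN_\theta^\pm$ and put
\[
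 g:=(\alpha^-)^{-1}\circ\alpha^+\in G(\DD[1/z]).
\]
The double coset $G(\DD)\,g\,G(\DD)$ is independent of the choices and compatible with enlarging $M$. For $N\in\langle M\rangle$, the position of $g(\DD\otimes N^B)$ relative to $\DD\otimes N^B$ is that of $N_\theta^+$ relative to $N_\theta^-$. In particular,
\begin{equation}\label{EqInt}
 N\text{ is effective}\iff\text{the matrix of $g$ on $N^B$ has entries in }\DD .
\end{equation}

\begin{definition}
For $0\neq f\in\Fb[G]$ and $\gamma\in\mathcal{G}$, we put
\[
 v(f):=\min_{a,b\in G(\Fb)}\ord f(agb),\qquad\Xi_f(\gamma):=v(\gamma f).
\]
\end{definition}

\begin{Lemma}
The function $v$ is a well-defined valuation on $R$ which is trivial on $\Fb^\times$. We have $\Xi_f\in\mathcal{C}$ and $\Xi_{ff'}=\Xi_f+\Xi_{f'}$.
\end{Lemma}

\begin{proof}
Write $f(axb)=\sum_iu_i(a,b)f_i(x)$ with linearly independent $u_i\in\Fb[G\times G]$. The $f_i$ span the same space as the two-sided translates of $f$, so $v(f)=\min_i\ord f_i(g)$. This is the Gauss valuation of the nonzero element
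\[
 f(agb)=\sum_if_i(g)\,u_i\in\DD[1/z]\otimes_{\Fb}\Fb[G\times G].
\]
The Gauss valuation is multiplicative because $\Fb[G\times G]$ is a domain. For $k,k'\in G(\DD)$, the value at $kgk'$ of a translate of $f$ is a $\DD$-linear combination of the $f_i(g)$. So replacing $g$ by $kgk'$ does not decrease $v(f)$, and by symmetry it does not change it. Thus $v$ is independent of $g$ and $M$. Finally, $\Xi_f$ is locally constant because the stabilizer of $f$ in $\mathcal{G}$ is open.
\end{proof}

\begin{Proposition}\label{PropEff}
A nonzero $f\in R$ lies in $R^+$ if and only if $\Xi_f\geq0$.
\end{Proposition}

\begin{proof}
The span of the matrix coefficients of a representation is stable under translations. So \eqref{EqInt} gives $v\geq0$ on $R^+$, and the ``only if'' part follows because $R^+$ is $\mathcal{G}$-stable.

Suppose that $\Xi_f\geq0$. By Lemma \ref{LemPerfect}, we may replace $f$ by $f^{p^k}$. We may thus assume that $f=\sum_ic_if_i$, where $f_i\in F[\Gamma_M]$ and the $c_i$ form a basis of a finite Galois extension of $F$. Each $f_i$ is an $\Fb$-linear combination of the conjugates $\gamma f$, so $v(f_i)\geq0$.

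Let $N^B\subset F[\Gamma_M]$ be the subrepresentation of the right regular representation generated by $f_i$, where $N\in\langle M\rangle$. Over $\Fb$, it is spanned by the right translates of $f_i$, and its dual is spanned by evaluations at points of $G(\Fb)$. Its matrix coefficients are therefore linear combinations of two-sided translates of $f_i$. By \eqref{EqInt}, $N$ is effective. Since $f_i$ is a matrix coefficient of $N^B$, we get $f_i\in R^+$.
\end{proof}

\subsection{Pre-$t$-motives with coefficients}\label{SScoeff}
We now construct enough objects of rank one over a finite extension $E\subset\Fb$ of $F$, which need not be separable. Let $O_E$ be the integral closure of $\Fq[t]$ in $E$, and let $X:=\operatorname{Spec}O_E$. This is a smooth affine curve over $\Fq$. We put
\[
 \EE:=\Kb(t)\otimes_FE,\qquad\TT_E:=\TT\otimes_{\Fq[t]}O_E,\qquad\LL_E:=\LL\otimes_FE,
\]
with twisting acting on the first factors. Each of these rings is a product of domains, indexed by the geometric components of $X$, and twisting permutes the factors cyclically.

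The ring $\EE$ consists of the rational functions on $X_{\Kb}$. The ring $\TT_E$ is the completion of $\Ci\otimes_{\Fq}O_E$ for the norm $\|\cdot\|$ in which $\Fq$-bases of $O_E$ are orthonormal. Each factor of $\TT_E$ is a Dedekind domain on which $\|\cdot\|$ is multiplicative. The maximal ideals of $\TT_E$ correspond to the points of
\[
 X^\circ:=\{y\in X(\Ci)\mid|t(y)|\leq1\}.
\]
Every $y\in X^\circ$ has a reduction $\bar{y}\in X(\Fqb)\subset X^\circ$. Twisting acts on points and divisors, with $\dv(h^{(i)})=(\dv h)^{(i)}$. We call $a\in\LL_E^\times$ a \textit{coboundary} if $a=\psi^{(-1)}/\psi$ for some $\psi\in\LL_E^\times$.

\begin{Lemma}\label{LemAffinoid}
The following hold.
\begin{enumerate}
\item For $y\in X^\circ$, the divisor $[y]-[\bar{y}]$ on $X^\circ$ is the divisor of an element of $\LL_E^\times$.
\item Let $k$ be $\Fqb$ or $\Kb$. If the divisor of $a\in\LL_E^\times$ is supported in $X(k)$, then $a/h$ is a coboundary for some $h\in(k(t)\otimes_FE)^\times$.
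\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The points $y$ and $\bar{y}$ are sections of a smooth curve over the valuation ring of $\Ci$. They agree modulo a constant $c$ with $0<|c|<1$. Hence they define invertible ideals of the unit ball of $\TT_E$ which are isomorphic as modules modulo $c$. By projectivity, this isomorphism lifts to a homomorphism. The lift is an isomorphism by Nakayama's lemma, since the unit ball is $c$-adically complete. Inverting $c$ gives the assertion.

(2) If $a_1\in\TT_E$ and $\|a_1-1\|<1$, then $a_1$ is a coboundary, with $\psi=\prod_{i\geq1}a_1^{(i)}$. A unit which is constant on each of the $m$ components is also a coboundary. Indeed, for $\psi$ of the same kind, the condition reduces to one equation $\psi_0^{q^m-1}=c$ with $c\in\Ci^\times$.

After multiplying $a$ by such a unit and by an element of $k[t]$, we may assume that $a\in\TT_E$ has norm $1$ on each component. We have $a\TT_E=I\TT_E$ for an ideal $I$ of $k\otimes_{\Fq}O_E$. It suffices to find $h\in I$ with $\|h-a\|<1$, for then $h/a\in\TT_E$ and $\|h/a-1\|<1$. If $k=\Kb$, such an $h$ exists because $I$ is dense in $I\TT_E$. If $k=\Fqb$, then a $k$-basis $(e_i)$ of $I$ is orthonormal and its $\Ci$-span is dense in $I\TT_E$. So $a=\sum c_ie_i$ with $|c_i|\leq1$ and $c_i\to0$, and we take $h=\sum\bar{c}_ie_i$.
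\end{proof}

For $h\in\EE^\times$ and $y\in X(\Kb)\setminus X^\circ$, we put
\[
 d_h(y):=\sum_{i\in\mathbb{Z}}\ord_{y^{(i)}}(h).
\]
The first step of the next proof is the usual construction of shtuka functions, as in \cite{Sin} and \cite{BCPW}. The second step corrects the function so that it becomes a coboundary.

\begin{Proposition}\label{PropShtuka}
For every $y\in X(\Kb)\setminus X^\circ$, there is a coboundary $h\in\EE^\times$ such that $d_h$ is the indicator function of the orbit of $y$.
\end{Proposition}

\begin{proof}
On the smooth completion of $X$, choose a point $y_\infty$ at infinity on the same geometric component as $y$. The classes of divisors of degree $0$ on each component are the points of an abelian variety over $\Fq$. By Lang's theorem, Frobenius minus the identity is surjective on its $\Kb$-points. Applying this to $[y]-[y_\infty]$ and restricting to $X$, we find $h_0\in\EE^\times$ and a divisor $W$ on $X_{\Kb}$ with
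\[
 \dv h_0=[y]+W^{(-1)}-W .
\]
Then $d_{h_0}$ is the required indicator function.

By Lemma \ref{LemAffinoid} (1), there is $\eta\in\LL_E^\times$ with $\dv\eta=W|_{X^\circ}-W'$, where $W'$ is supported in $X(\Fqb)$. The divisor of $h_0\eta/\eta^{(-1)}$ on $X^\circ$ is $W'^{(-1)}-W'$. By Lemma \ref{LemAffinoid} (2), the function $h:=h_0/h_1$ is a coboundary for some $h_1\in(\Fqb(t)\otimes_FE)^\times$. All zeros and poles of $h_1$ on $X$ lie in $X^\circ$, so $d_h=d_{h_0}$.
\end{proof}

Suppose that $E$ acts $F$-linearly on a pre-$t$-motive $N$. By functoriality, the lattices $N_x^\pm$ are stable under $O_E$. We write $N_y^\pm$ for their localizations at a point $y\in X(\Kb)$ over $x$, and $\mathfrak{m}_y$ for the maximal ideal at $y$.

For a coboundary $h=\psi^{(-1)}/\psi$ in $\EE^\times$, let $N_h:=\EE\psi\subset\LL_E$, with $\sigma$ acting by twisting. It is rigid analytically trivial, with $N_h^B=E$. Since $\sigma^k\psi=h^{(1-k)}\cdots h^{(k)}\,\sigma^{-k}\psi$, we have
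\begin{equation}\label{EqNh}
 (N_h)_y^+=\mathfrak{m}_y^{d_h(y)}(N_h)_y^-\qquad(y\in X(\Kb)\setminus X^\circ).
\end{equation}

\subsection{Units and line bundles}\label{SSunits}
Let $\mathcal{X}\subset R^\times$ be the group of characters of $\Gamma_{\Fb}$. By (G1) we have $R^\times=\Fb^\times\times\mathcal{X}$, and by Lemma \ref{LemPerfect} the group $\mathcal{X}$ is a $\Zp$-module. For $\chi\in\mathcal{X}$ we have simply $v(\chi)=\ord\chi(g)$.

The next proposition classifies $t$-motives of rank one over their coefficient field. For CM fields and generalized CM types, the corresponding existence and uniqueness statements are proved in \cite{BCPW}. We need arbitrary separable fields and arbitrary types.

\begin{Proposition}\label{PropChar}
The map $\chi\mapsto\Xi_\chi$ is an isomorphism $\mathcal{X}\to\mathcal{C}$.
\end{Proposition}

\begin{proof}
We first prove surjectivity. Let $E/F$ be finite Galois. The points of $X(\Kb)$ over $\theta$ are $y_\gamma:=\iota^{-1}\circ\gamma|_{O_E}$ for $\gamma\in\operatorname{Gal}(E/F)$, and they lie in distinct orbits. Fix $\gamma_0$ and apply Proposition \ref{PropShtuka} to $y_{\gamma_0}$. By \eqref{EqNh}, the resulting $N_h$ is an effective $t$-motive. The group $\Gamma$ acts on $N_h^B=E$ through a character $\chi\in E\otimes_FF[\Gamma]$.

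Write $(N_h)_\theta^+=h'(N_h)_\theta^-$ with $h'\in\EE^\times$, so that $\ord_{y_\gamma}h'=d_h(y_\gamma)$. The isomorphisms $\alpha^\pm$ are $E$-linear by functoriality. Hence $g$ acts as multiplication by $(j\otimes1)(h')$, up to a unit of $\DD\otimes_FE$. The homomorphism $j\otimes\gamma:\mathcal{O}_\theta\otimes_FE\to\DD$ reduces to evaluation at $y_\gamma$ followed by $\iota$. It sends the uniformizer $t-\theta$ at $y_\gamma$ to $z$. Therefore
\[
 \ord\,(\gamma\chi)(g)=\ord\,(j\otimes\gamma)(h')=d_h(y_\gamma).
\]
So $\Xi_\chi$ is the indicator function of $\{\gamma\in\mathcal{G}\mid\gamma|_E=\gamma_0\}$. These functions generate $\mathcal{C}$ over $\Zp$.

Now suppose that $\Xi_\chi=0$. Replacing $\chi$ by $\chi^{p^k}$, we may assume that $\chi\in E\otimes_FF[\Gamma]$ with $E/F$ finite Galois. Let $N$ be the $t$-motive with $N^B=E$ on which $\Gamma$ acts by $\chi$. Then $g$ acts by a unit of $\DD\otimes_FE$, so $N_\theta^+=N_\theta^-$. By Lemma \ref{LemModel}, $N$ comes from a pair $(\Phi,\Psi)$ as in \eqref{EqPair} with $s=0$. In particular, $\det\Psi$ is constant.

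We regard $N$ as an $\EE$-submodule of $\LL\otimes_FN^B=\LL_E$. It has the $\Kb(t)$-basis $\mathbf{m}=\Psi\mathbf{b}$, where $\mathbf{b}$ is an $F$-basis of $E$. Also, $N=\EE\psi$ for some $\psi\in\LL_E^\times$. Since $\Psi$ is entire, we may clear denominators and assume that $\psi$ is holomorphic on the whole rigid analytic curve $X_{\Ci}$. As $\psi\mathbf{b}$ is another basis of $N$, the norm of $\psi$ from $\LL_E$ to $\LL$ lies in $\Kb(t)^\times\det\Psi=\Kb(t)^\times$. Hence $\psi$ has only finitely many zeros.

By the Newton polygon, a holomorphic function without zeros on a punctured disc has at worst a pole at the center. So $\psi$ is meromorphic on the completed curve, and it is therefore a rational function. It follows that the entries of $\Psi$ lie in $\Ci(t)$. They are entire with Taylor coefficients in $\Kb$, so they lie in $\Kb[t]$. Then $\mathbf{b}=\Psi^{-1}\mathbf{m}$ is a $\sigma$-invariant basis of $N$. Thus $N$ is trivial and $\chi=1$.
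\end{proof}

To treat line bundles we use a lifting property. It is modeled on Tate's theorem on projective Galois representations, and on Serre's question whether the same holds for motivic Galois groups \cite[\S8]{Ser}.

\begin{Lemma}\label{LemLift}
Every homomorphism $\rho:\Gamma_{\Fb}\to\PGL_n$ lifts to $\GL_n$.
\end{Lemma}

\begin{proof}
The homomorphism $\rho$ is defined over a finite extension $E$ of $F$, and it makes $\Gamma$ act on $\Mat_n(E)$ by $E$-algebra automorphisms. The corresponding $t$-motive is an $\EE$-subalgebra $\mathcal{A}\subset\Mat_n(\LL_E)$ which is stable under twisting and satisfies $\LL_E\otimes_{\EE}\mathcal{A}=\Mat_n(\LL_E)$. The factors of $\EE$ are function fields of curves over $\Kb$. So Tsen's theorem and the Skolem--Noether theorem give
\[
 \mathcal{A}=Y\Mat_n(\EE)Y^{-1}
\]
for some $Y\in\GL_n(\LL_E)$. The matrix $Y^{-1}Y^{(-1)}$ normalizes $\Mat_n(\EE)$, and hence
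\[
 Y^{(-1)}=\lambda YB\qquad(\lambda\in\LL_E^\times,\ B\in\GL_n(\EE)).
\]
We are free to multiply $Y$ by an element of $\LL_E^\times$, which multiplies $\lambda$ by a coboundary. We do so three times.

Let $W$ be the part of $\dv(\det Y)$ supported outside $X(\Kb)$. Taking determinants, we see that $W^{(-1)}-W$ is $n$ times the corresponding part of $\dv\lambda$. Points outside $X(\Kb)$ have infinite orbits and $W$ has finite support, so $W$ is divisible by $n$. By Lemma \ref{LemAffinoid} (1), we can rescale $Y$ so that $W=0$. Then $\dv\lambda$ is supported in $X(\Kb)$.

By Lemma \ref{LemAffinoid} (2), we can rescale $Y$ again so that $\lambda\in\EE^\times$. Now $N:=Y\EE^n\subset\LL_E^n$ is stable under twisting. It is a rigid analytically trivial pre-$t$-motive with $N^B=E^n$ and $\End_{\EE}(N)=\mathcal{A}$.

For an $O_E$-stable lattice $\Lambda\subset N$, we have $\sigma^k\End(\Lambda)=\End(\sigma^k\Lambda)$ inside $\mathcal{A}$. Hence $\mathcal{A}_y^\pm=\End(N_y^\pm)$. Let $y\in X(\Kb)\setminus X^\circ$ be such that $t(y)$ is not in the orbit of $\theta$. Since $\mathcal{A}$ is a $t$-motive, the two orders $\mathcal{A}_y^\pm$ coincide. This forces $N_y^+=\mathfrak{m}_y^{d(y)}N_y^-$ for an integer $d(y)$. The function $d$ is constant on orbits and vanishes on all but finitely many of them.

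By Proposition \ref{PropShtuka}, there is a coboundary $h=\psi^{(-1)}/\psi\in\EE^\times$ with $d_h=-d$ at all these points. Replacing $Y$ by $\psi Y$ replaces $N$ by $N_h\otimes_{\EE}N$, which is a $t$-motive by \eqref{EqNh}. Then $\Gamma$ acts $E$-linearly on $N^B=E^n$. The multiplication $\mathcal{A}\otimes N\to N$ is a morphism of $t$-motives, so this action lifts $\rho$.
\end{proof}

\begin{Corollary}\label{CorPic}
Let $G$ be a level and let $I\subset\Fb[G]$ be an invertible ideal. Then $IR$ is principal.
\end{Corollary}

\begin{proof}
By (G2), the $\mathbb{G}_m$-torsor attached to $I$ is a central extension $H$ of $G$ by $\mathbb{G}_m$. The regular representation of $H$ contains a nonzero finite dimensional subrepresentation $V$ on which $\mathbb{G}_m$ acts with weight one. We have $H=G\times_{\PGL(V)}\GL(V)$. By Lemma \ref{LemLift}, the map $\Gamma_{\Fb}\to G$ lifts to $H$. So the torsor becomes trivial over $R$, and $IR\simeq I\otimes R$ is free.
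\end{proof}

\subsection{\'Etale isogenies between levels}\label{SSetale}
We show that the \'etale isogenies onto a given level have bounded degree. The proof reduces to tori and vector groups, which we treat by means of the point $g$.

Let $\mathcal{M}\subset R$ be the group of homomorphisms $\Gamma_{\Fb}\to\mathbb{G}_a$. By Lemma \ref{LemPerfect}, it is a left module over the skew Laurent polynomial ring $\mathcal{D}:=\Fb[\phi,\phi^{-1}]$, where $\phi x=x^p$. The ring $\mathcal{D}$ is a left and right principal ideal domain.

\begin{Lemma}\label{LemFinite}
The $\Zp$-module $\mathcal{X}$ and the $\mathcal{D}$-module $\mathcal{M}$ are torsion-free, and their submodules of finite rank are finitely generated.
\end{Lemma}

\begin{proof}
It suffices to embed each module into a product of copies of its ring of scalars. Indeed, a submodule of finite rank then injects into a product of finitely many of these copies. For $\mathcal{X}$, such an embedding is given by Proposition \ref{PropChar}.

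For $x\in\mathcal{M}$, the class $[x]$ of $x(g)$ in $\DD[1/z]/\DD$ is independent of the choice of $g$, and $x\mapsto[x]$ is $\mathcal{D}$-linear. The target is free over $\mathcal{D}$, with basis the elements $z^{-n}$ for $n\geq1$ prime to $p$. For $\gamma\in\mathcal{G}$, the map $x\mapsto[\gamma x]$ becomes linear once the module structure of the target is twisted by $\gamma$, and the twisted module is still free. So it remains to show that $x=0$ if $[\gamma x]=0$ for all $\gamma$.

In that case $x\in R^+$ by Proposition \ref{PropEff}. Write $x=\sum_ic_ix_i$, where the $c_i\in\Fb$ are linearly independent over $F$ and $x_i\in F[\Gamma]$. Each $x_i$ is a homomorphism $\Gamma\to\mathbb{G}_a$ lying in $F[\Gamma]^+$. It defines an extension $N$ of the trivial $t$-motive by itself, on which $g$ acts by an integral unipotent matrix. Hence $N_\theta^+=N_\theta^-$, and Lemma \ref{LemModel} gives a lattice $\Lambda\subset N$ with $\sigma\Lambda=\Lambda$.

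A twisting-invariant fractional ideal of $\Kb[t]$ has a generator in $F$. So $\Lambda$ has a basis $m_1,m_2$ with $\sigma m_1=m_1$ and $\sigma m_2=m_2+um_1$, where $u\in\Kb[t]$. We can solve $w-w^{(-1)}=u$ in $\Kb[t]$ coefficient by coefficient, and then $m_2+wm_1$ is fixed by $\sigma$. Thus $N$ is trivial and $x_i=0$.
\end{proof}

\begin{Lemma}\label{LemComm}
Let $H$ be a level which is a torus or a vector group. For isogenies of levels $H'\to H$ with $H'$ of the same kind, the number of $\Fb$-points of the kernel is bounded.
\end{Lemma}

\begin{proof}
The characters, respectively the homomorphisms to $\mathbb{G}_a$, of $H$ generate a submodule of finite rank of $\mathcal{X}$, respectively of $\mathcal{M}$. By Lemma \ref{LemFinite}, its saturation has finitely many generators $x_1,\dots,x_m$. They are algebraic over the function field $\Fb(H)$. The ring $\Fb[H']$ is generated by elements of this saturation. So $\Fb(H')$ lies in the perfect closure of $\Fb(H)(x_1,\dots,x_m)$, and its separable degree over $\Fb(H)$ is bounded. That degree is the number of points of the kernel.
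\end{proof}

The passage to general groups uses the classical observation that commutators in a central extension depend only on the quotient. For algebraic groups, compare Kamgarpour's true commutator \cite{Kam}.

\begin{Proposition}\label{PropEtale}
For each level $G$, the \'etale isogenies of levels $G'\to G$ have bounded degree.
\end{Proposition}

\begin{proof}
Put $d:=\dim G$ and let $\Pi$ be the kernel, which is central by (G4). In this proof, ``bounded'' means bounded in terms of $G$. For a word $w$ in $k$ letters, let $w(G')$ be the subgroup generated by the values of $w$. It is closed, connected and normal.

Suppose that the word map $G'^k\to G'$ is invariant under $\Pi^k$, so that it factors through $G^k$. By (G3), a product of $2d$ expressions $w(\cdot)w(\cdot)^{-1}$ gives surjections
\[
 G^{4dk}\longrightarrow w(G')\longrightarrow w(G)
\]
whose composite does not depend on $G'$. The function field of $w(G')$ thus lies in the algebraic closure of $\Fb(w(G))$ in $\Fb(G^{4dk})$, which is a finite extension of $\Fb(w(G))$. Hence, for a fixed such word,
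\begin{equation}\label{EqWord}
 \#(\Pi\cap w(G'))\ \text{is bounded.}
\end{equation}

First take $w=[x_1,x_2]$. The group $\Pi/(\Pi\cap w(G'))$ embeds into the kernel of the isogeny of abelianizations $T'\times U'\to T\times U$, where $T,T'$ are tori and $U,U'$ are unipotent. Lemma \ref{LemComm} applies to $T'\to T$, and $U'$ is killed by $p^d$. Together with \eqref{EqWord}, this shows that the prime-to-$p$ part of $\Pi$ has bounded order and that its $p$-part has bounded exponent.

It remains to bound $\Pi/\Pi^p$. Replacing $G'$ by $G'/\Pi^p$, we may assume that $\Pi$ is killed by $p$. Then \eqref{EqWord} applies to $w=[x_1,x_2]\,x_3^p$. By (G4), the map $G'/w(G')\to G/w(G)$ is an isogeny of vector groups. Its kernel contains $\Pi/(\Pi\cap w(G'))$, which is therefore bounded by Lemma \ref{LemComm}.
\end{proof}

We call a level $G$ \textit{saturated} if every map of levels $G'\to G$ has connected kernel.

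\begin{Corollary}\label{CorSat}
The following hold.
\begin{enumerate}
\item Every level $G$ admits an \'etale isogeny of levels $G'\to G$ with $G'$ saturated.
\item Let $G'\to G$ be a map of levels with $G$ saturated. The pullback of a prime divisor of $G$ has the form $p^kZ$, where $k\geq0$ and $Z$ is a prime divisor of $G'$.
\end{enumerate}
\end{Corollary}

\begin{proof}
(1) Choose an \'etale isogeny $G'\to G$ of maximal degree. If a map of levels $G''\to G'$ has kernel $N$, then $G''/N^\circ\to G'$ is an \'etale isogeny. Maximality gives $N=N^\circ$.

(2) Let $N$ be the kernel. Since $G'$ is smooth and $\Fb$ is perfect, $N_{\mathrm{red}}$ is a smooth connected normal subgroup of $G'$. The map $G'/N_{\mathrm{red}}\to G$ is finite and purely inseparable, so it pulls a prime divisor back to $p^k$ times a prime divisor. The map $G'\to G'/N_{\mathrm{red}}$ is smooth with geometrically irreducible fibers, so it pulls prime divisors back to prime divisors.
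\end{proof}

\subsection{Proof of Theorem \ref{main} and its consequences}\label{SSproof}
We call $f\in R$ \textit{prime} if, on some saturated level $G$ with $f\in\Fb[G]$, its divisor has the form $p^kZ$ with $Z$ a prime divisor. By Corollary \ref{CorSat} (2), the same then holds on all saturated levels above $G$.

We call two primes $f$ and $f'$ \textit{equivalent} if $f'\in R^\times f^{p^k}$ for some $k\in\mathbb{Z}$. This happens exactly when their divisors have the same support on all sufficiently high saturated levels. We choose a set $\mathcal{Q}_0$ of representatives of the equivalence classes. By Proposition \ref{PropChar}, we can multiply each of them by a character so that
\begin{equation}\label{EqNorm}
 \Xi_f=0\qquad(f\in\mathcal{Q}_0).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Let $0\neq x\in R$, and choose a saturated level $G$ with $x\in\Fb[G]$. As $G$ is smooth, we have $x\Fb[G]=\prod_iI_i^{n_i}$, where the $I_i$ are the invertible ideals of prime divisors. By Corollary \ref{CorPic}, $I_iR=f_iR$ for some $f_i\in R$. On a saturated level $G'$ above $G$ with $f_i\in\Fb[G']$, faithful flatness gives $f_i\Fb[G']=I_i\Fb[G']$. So $f_i$ is prime by Corollary \ref{CorSat} (2). Since $x\in R^\times\prod_if_i^{n_i}$, we obtain
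\begin{equation}\label{EqFact}
 x=c\,\chi\prod_{f\in\mathcal{Q}_0}f^{e_f}\qquad(c\in\Fb^\times,\ \chi\in\mathcal{X},\ e_f\in\Zp)
\end{equation}
with all $e_f\geq0$. By taking quotients, every nonzero element of the fraction field of $R$ has such an expression, with exponents of either sign.

The expression is unique. Indeed, suppose that the right-hand side of \eqref{EqFact} equals $1$. Raise it to a power of $p$ so that the exponents become integers, and take its divisor on a sufficiently high saturated level. The primes that occur have distinct supports, so all $e_f$ vanish. Then $c=\chi=1$.

Since $R$ is perfect, existence and uniqueness together show that \eqref{EqFact} lies in $R$ if and only if all $e_f\geq0$. In that case \eqref{EqNorm} gives $\Xi_x=\Xi_\chi$. By Proposition \ref{PropEff}, we then have $x\in R^+$ if and only if $\Xi_\chi\geq0$.

Finally, put $\mathcal{Q}:=\per(\mathcal{Q}_0)$, and define $\mathbf{p}$ by $\mathbf{p}(\Xi_\chi):=\per(\chi)$ using Proposition \ref{PropChar}. As $\Xi_{\chi_C}=1$, we have $\mathbf{p}(1)\in\Kb^\times\tpi$. The theorem now follows from Proposition \ref{PropPer}.
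\end{proof}

The proof of Proposition \ref{PropChar} shows that, for the indicator function $\Xi$ of a coset of an open normal subgroup, $\mathbf{p}(\Xi)$ is a period of one of the $t$-motives $N_h$. This is the description given in the introduction.

\begin{proof}[Proof of Corollary \ref{CorUnits}]
Assertions (1) and (2) follow by applying Theorem \ref{main} to $x$ and $1/x$. Perfectness is Lemma \ref{LemPerfect}. A greatest common divisor of two nonzero periods is obtained by taking the pointwise minimum of the functions $\Xi$ and the minima of the exponents. A domain with greatest common divisors is integrally closed. Finally, an $m$-th root of $\tpi$ lies in $\PP$ if and only if the constant function $1/m$ belongs to $\mathcal{C}$.
\end{proof}

The profinite group $\mathcal{G}$ has no isolated points. So a nonzero $\Xi\geq0$ is always a sum of two nonzero elements of $\mathcal{C}$ with disjoint supports. Hence Theorem \ref{main} shows that the irreducible periods are exactly the numbers $cy^{p^k}$ with $c\in\Kb^\times$, $y\in\mathcal{Q}$ and $k\in\mathbb{Z}$. By Proposition \ref{PropChar}, these are the values $\per(f)$ at primes $f$ with $\Xi_f=0$.

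\begin{proof}[Proof of Theorem \ref{ThmIrr}]
Up to a factor in $K^\times$, the numbers in (1) and (2) have the form $\mathcal{L}(\theta)$ of Example \ref{ExLog}. For (1), we take for $u$ the Anderson--Thakur polynomial \cite{AT90}. For (2), we take $n=1$ and let $u$ be the Carlitz exponential of $\lambda/\theta^k$ with $k$ large. In both cases $\mathcal{L}(\theta)$ and $\tpi$ are algebraically independent, by \cite{CY} and \cite[Theorem 1.2.6]{Pap} respectively.

Example \ref{ExLog} and Corollary \ref{CorSat} (1) show that the function $f$ in \eqref{Eqf} is prime. As $f\in R^+$, we have $\Xi_f\geq0$. Each conjugate $\gamma f$ again has the form \eqref{Eqf}, and it differs from its left translate by $(1,1)$ by a nonzero constant. So $v(\gamma f)\leq0$, and hence $\Xi_f=0$. This proves (1) and (2).

For (3), let $r\geq2$ be the rank. By \cite[\S\S3.3--3.4]{CP}, there is a pair $(\Phi,\Psi)$ as in \eqref{EqPair} with $s=1$ such that the entries of $\Psi(\theta)^{-1}$ span the same $\Kb$-vector space as the periods and quasi-periods. They generate a field of transcendence degree $r^2$ \cite[\S1.2]{CP}. So the associated level is $\GL_r$, and our number is $\per(f)$ for a nonzero linear form $f$ in the matrix entries. The divisor of $f$ on $\GL_r$ is prime because $r\geq2$. The two-sided translates of $\gamma f$ span all linear forms. By Lemma \ref{LemModel}, $v(\gamma f)$ is therefore the least order at $\theta$ of an entry of $\Phi$. This order is $0$ since $s=1<r$, so $\Xi_f=0$.

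It remains to see that $\GL_r$ is saturated. Let $G'\to\GL_r$ be an \'etale isogeny of levels with kernel $\Pi$. Since $\mathrm{SL}_r$ is simply connected, the derived group of $G'$ maps isomorphically onto it. So $\Pi$ embeds into the abelianization $\mathbb{G}_m$ of $G'$. Hence $\det=\chi^m$ for a character $\chi$ and an integer $m\geq1$ whose prime-to-$p$ part is divisible by $\#\Pi$. We have $\Xi_{\det}=1$, so $1/m\in\Zp$ and $\Pi$ is trivial. By Corollary \ref{CorSat} (1), the level $\GL_r$ is saturated. Thus $f$ is prime, which proves (3).

The last assertion of the theorem follows by comparing exponents in Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{And} G.~W. Anderson, \textit{$t$-motives}, Duke Math. J. \textbf{53} (1986), 457--502.

\bibitem{ABP} G.~W. Anderson, W.~D. Brownawell and M.~A. Papanikolas, \textit{Determination of the algebraic relations among special $\Gamma$-values in positive characteristic}, Ann. of Math. \textbf{160} (2004), 237--313.

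\bibitem{AT90} G.~W. Anderson and D.~S. Thakur, \textit{Tensor powers of the Carlitz module and zeta values}, Ann. of Math. \textbf{132} (1990), 159--191.

\bibitem{AT09} G.~W. Anderson and D.~S. Thakur, \textit{Multizeta values for $\mathbb{F}_q[t]$, their period interpretation, and relations between them}, Int. Math. Res. Not. (2009), 2038--2055.

\bibitem{Bor} A. Borel, \textit{Linear algebraic groups}, 2nd ed., Springer, 1991.

\bibitem{BCPW} W.~D. Brownawell, C.-Y. Chang, M.~A. Papanikolas and F.-T. Wei, \textit{Function field analogue of Shimura's conjecture on period symbols}, arXiv:2203.09131.

\bibitem{CP} C.-Y. Chang and M.~A. Papanikolas, \textit{Algebraic independence of periods and logarithms of Drinfeld modules}, with an appendix by B. Conrad, J. Amer. Math. Soc. \textbf{25} (2012), 123--150.

\bibitem{CY} C.-Y. Chang and J. Yu, \textit{Determination of algebraic relations among special zeta values in positive characteristic}, Adv. Math. \textbf{216} (2007), 321--345.

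\bibitem{CT} J.-L. Colliot-Th\'el\`ene, \textit{R\'esolutions flasques des groupes lin\'eaires connexes}, J. Reine Angew. Math. \textbf{618} (2008), 77--133.

\bibitem{DM} P. Deligne and J.~S. Milne, \textit{Tannakian categories}, in: Hodge cycles, motives, and Shimura varieties, Lecture Notes in Math. \textbf{900}, Springer, 1982, 101--228.

\bibitem{FR14} S. Fischler and T. Rivoal, \textit{On the values of $G$-functions}, Comment. Math. Helv. \textbf{89} (2014), 313--341.

\bibitem{FR26} S. Fischler and T. Rivoal, \textit{The ring of values of $E$-functions is not a field}, arXiv:2610.16603.

\bibitem{HJ} U. Hartl and A.-K. Juschka, \textit{Pink's theory of Hodge structures and the Hodge conjecture over function fields}, in: $t$-motives: Hodge structures, transcendence and other motivic aspects, European Mathematical Society, 2020.

\bibitem{Kam} M. Kamgarpour, \textit{Stacky abelianization of algebraic groups}, Transform. Groups \textbf{14} (2009), 825--846.

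\bibitem{KZ} M. Kontsevich and D. Zagier, \textit{Periods}, in: Mathematics unlimited---2001 and beyond, Springer, 2001, 771--808.

\bibitem{Lai} L. Lai, \textit{A polynomial basis for the multizeta algebra in positive characteristic}, arXiv:2609.24773.

\bibitem{Pap} M.~A. Papanikolas, \textit{Tannakian duality for Anderson--Drinfeld motives and algebraic independence of Carlitz logarithms}, Invent. Math. \textbf{171} (2008), 123--174.

\bibitem{Ros} M. Rosenlicht, \textit{Toroidal algebraic groups}, Proc. Amer. Math. Soc. \textbf{12} (1961), 984--988.

\bibitem{Ser} J.-P. Serre, \textit{Propri\'et\'es conjecturales des groupes de Galois motiviques et des repr\'esentations $\ell$-adiques}, in: Motives, Proc. Sympos. Pure Math. \textbf{55}, Part 1, Amer. Math. Soc., 1994, 377--400.

\bibitem{Sin} S.~K. Sinha, \textit{Periods of $t$-motives and transcendence}, Duke Math. J. \textbf{88} (1997), 465--535.

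\bibitem{Wal} M. Waldschmidt, \textit{Transcendence of periods: the state of the art}, Pure Appl. Math. Q. \textbf{2} (2006), 435--463.

\end{thebibliography}

\end{document}
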